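\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\title[Unconditional uniqueness down to the critical regularity]{Unconditional uniqueness for nonlinear Schr\"odinger equations and Gross--Pitaevskii hierarchies down to the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the nonlinear Schr\"odinger equation on $\R^d$ with a power-type nonlinearity has at most one solution in $C([0,T];H^s)$ whenever $s\ge0$ is at least the scaling exponent and the nonlinearity is locally integrable on $H^s$. There is a single exception, the quadratic equation in $L^2(\R^4)$, where for the focusing sign every initial datum has infinitely many solutions. This settles the unconditional uniqueness problem that goes back to Kato (1995), and includes the mass-critical equation in $L^2(\R^d)$ for $d\ge5$. For the cubic equation on rectangular tori we prove uniqueness for $s\ge\frac13$ when $d=2$ and for $s>\frac12$ when $d=3$. Uniqueness for the corresponding Gross--Pitaevskii hierarchies follows. The main tool is an identity for the time increments of a solution, which yields a gain of integrability beyond the range of the inhomogeneous Strichartz estimates.
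\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main results}

This paper concerns the regularity at which solutions of the nonlinear Schr\"odinger equation (NLS), and of the associated Gross--Pitaevskii (GP) hierarchies, are unique when no auxiliary space-time bound is assumed.

Let $I=[0,T]$, $d\ge1$ and $\alpha>0$. We consider
\begin{equation}\label{nls}
i\partial_tu+\Delta u=F(u)\qquad\text{on }I\times\R^d,
\end{equation}
where $F:\mathbb C\to\mathbb C$ satisfies
\begin{equation}\label{F}
F(0)=0,\qquad |F(z)-F(z')|\le C_F\,(1+|z|^\alpha+|z'|^\alpha)\,|z-z'|.
\end{equation}
The model case is $F(u)=\lambda|u|^\alpha u$, which is \emph{defocusing} for $\lambda=1$ and \emph{focusing} for $\lambda=-1$. Two exponents are attached to the problem:
\[
s_c=\frac d2-\frac2\alpha,\qquad s_e=\frac d2-\frac d{\alpha+1}.
\]
The first is the scaling exponent. For $s\ge0$, the condition $s\ge s_e$ says that $|u|^{\alpha+1}$ is locally integrable for every $u\in H^s$. The natural range for the uniqueness problem is therefore
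\begin{equation}\label{range}
s\ge\max\{0,s_c,s_e\}.
\end{equation}
A \emph{solution} is a function $u\in L^\infty(I;H^s)$ that satisfies \eqref{nls} in the sense of distributions. It has a weakly continuous representative, which we always use, and which satisfies Duhamel's formula in $H^{-d}$.

Our main result is the following.

\begin{thm}[Unconditional uniqueness on $\R^d$]\label{thm:main}
Assume \eqref{F} and \eqref{range}, and suppose that $(d,\alpha,s)\ne(4,1,0)$. Then two solutions of \eqref{nls} in $C(I;H^s)$ with the same initial datum coincide.

More generally, there is $\eps_0=\eps_0(d,\alpha,C_F)>0$ such that two solutions in $L^\infty(I;H^s)$ with the same initial datum coincide, provided that either $s>s_c$, or each of them satisfies
\begin{equation}\label{tail}
\sup_{t\in I}\|P_{>N}u(t)\|_{\dot H^s}\le\eps_0\qquad\text{for some }N\ge1.
\end{equation}
\end{thm}

Here $P_{>N}$ is a Littlewood--Paley projection. Condition \eqref{tail} holds for every $u\in C(I;H^s)$ by compactness, and also for every $u$ that is small in $L^\infty(I;\dot H^s)$. No sign condition, gauge invariance or further smoothness of $F$ is required. The excluded case is a true exception.

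\begin{thm}[The exceptional case]\label{thm:4d}
For every $u_0\in L^2(\R^4)$ there is $T>0$ such that the equation $i\partial_tu+\Delta u=-|u|u$ has infinitely many solutions in $C([0,T];L^2(\R^4))$ with $u(0)=u_0$.
\end{thm}

These two theorems answer the uniqueness question for the class \eqref{F} at every point of \eqref{range}. We do not decide whether the particular nonlinearity $F(u)=+|u|u$ has unique solutions at the exceptional point.

For the mass-critical equation, continuity in time can be dropped as well. Let $R$ be the ground state of $\Delta R-R+R^{1+4/d}=0$.

\begin{cor}[Mass-critical equation]\label{cor:mass}
Let $d\ge5$ and $F(u)=\lambda|u|^{4/d}u$ with $\lambda=\pm1$. Let $u\in L^\infty(I;L^2)$ be a solution, and if $\lambda=-1$ assume that $\sup_t\|u(t)\|_2<\|R\|_2$. Then $u$ is the restriction of a global solution in $C(\R;L^2)\cap L^{2+4/d}(\R\times\R^d)$. In particular $u$ conserves mass and is determined by $u(0)$.
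\end{cor}

We next consider the rectangular tori $\T^d=\prod_{j}\R/\ell_j\mathbb Z$, with arbitrary $\ell_j>0$.

\begin{thm}[Cubic equation on tori]\label{thm:tori}
Let $F(u)=\pm|u|^2u$. Assume that $d=2$ and $s\ge\frac13$, or that $d=3$ and $s>\frac12$. Then two solutions in $L^\infty(I;H^s(\T^d))$ with the same initial datum coincide.
\end{thm}

This is all of \eqref{range} for $d=2$. For $d=3$ it omits only the endpoint $s=\frac12$, which we do not treat.

Finally, let $n\ge1$ be an integer. The GP hierarchy associated with $F(u)=\lambda|u|^{2n}u$, $\lambda=\pm1$, is
\begin{equation}\label{gp}
i\partial_t\gamma^{(k)}=\sum_{j=1}^k[-\Delta_{x_j},\gamma^{(k)}]+\lambda\sum_{j=1}^kB_{j;k+1,\dots,k+n}\gamma^{(k+n)},\qquad k\ge1.
\end{equation}
It is cubic for $n=1$ and quintic for $n=2$. The contraction operator is linear, and acts on factorized states by
\[
B_{j;k+1,\dots,k+n}(|\phi\ra\la\phi|)^{\otimes(k+n)}=\big[|\phi(x_j)|^{2n},(|\phi\ra\la\phi|)^{\otimes k}\big].
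\]
As in \cite{CHPS,HTX2}, we consider sequences which at each time are \emph{admissible} (consistent bosonic density matrices) or \emph{limiting} (weak-$*$ limits of marginals of $N$-boson states). Such sequences are mixtures of factorized states, see Section \ref{sec:gp}, and the contraction is applied under the integral sign. We require the time-integrated form of \eqref{gp} to hold when tested against tensor products of functions in $C_c^\infty$, and we assume that
\begin{equation}\label{gpbound}
\operatorname{Tr}\,(|\nabla|^s)^{\otimes k}\gamma^{(k)}(t)(|\nabla|^s)^{\otimes k}\le M^{2k},\qquad k\ge1,\ t\in I.
\end{equation}

\begin{cor}[GP hierarchies]\label{cor:gp}
Let $\alpha=2n$. A solution of \eqref{gp} satisfying \eqref{gpbound} is determined by its initial data in each of the following cases:
\begin{enumerate}
\item on $\R^d$, for $s\ge s_e$, $s>s_c$ and any $M$;
\item on $\R^d$, for $s=s_c\ge s_e$ and $M\le\eps_0$;
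\item for $n=1$ and any $M$, on $\T^2$ with $s\ge\frac13$ and on $\T^3$ with $s>\frac12$.
\end{enumerate}
\end{cor}

The uniqueness theorem of Hong, Taliaferro and Xie for the 3d quintic GP hierarchy \cite{HTX2} is the case $d=3$, $n=2$ of (2). Much of (1) is also known, see \cite{HTX1,ALR}.

\subsection{Related works}

Kato \cite{Kato} introduced the notion of unconditional well-posedness. For $d\ge2$ and $0\le s<d/2$ he proved uniqueness in $L^\infty_tH^s$ when
\[
\alpha<\frac{\min\{4,\,2+2s\}}{d-2s},
\qquad\text{whereas \eqref{range} reads}\qquad
\alpha\le\frac{\min\{4,\,d+2s\}}{d-2s}.
\]
He also treated $d=1$ and $s\ge d/2$. For $s\ge1$ the critical case follows from the endpoint Strichartz estimate \cite{KT,Caz}, so the problem is to close the gap for $0\le s<1$. Parts of it were closed by Furioli and Terraneo \cite{FT}, Rogers \cite{Rog}, Win and Tsutsumi \cite{WT}, and Han and Fang \cite{HF}. They use spaces of negative order and the non-admissible Strichartz estimates of Foschi \cite{Fos} and Vilela \cite{Vil}. To our knowledge, none of these improvements goes beyond $\alpha=2/d$ when $s=0$. Theorem \ref{thm:main} reaches $\alpha=\min\{1,4/d\}$ for $d\ne4$, and all $\alpha<1$ for $d=4$.

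For the semilinear heat equation the picture in Lebesgue spaces is classical. Brezis and Cazenave \cite{BC} proved uniqueness in $C_tL^q$ for $q\ge\max\{\alpha+1,d\alpha/2\}$, except when $q=\alpha+1=d\alpha/2$. In that case uniqueness fails, by Ni and Sacks \cite{NS} and Terraneo \cite{Ter}, because of singular stationary solutions of the kind studied by Aviles \cite{Av}. Proposition \ref{prop:linear} below shows that the same uniqueness range holds for the NLS in $C_t(L^2\cap L^q)$, $q\ge2$. Theorem \ref{thm:4d} adapts the mechanism of \cite{NS,Ter}.

Uniqueness for GP hierarchies is a step in the derivation of the NLS from many-body dynamics. It was developed by Erd\H os, Schlein and Yau \cite{ESY}, Klainerman and Machedon \cite{KM}, and T.~Chen, Hainzl, Pavlovi\'c and Seiringer \cite{CHPS}. Hong, Taliaferro and Xie lowered the regularity to the level then known for the NLS \cite{HTX1}, and obtained the first result in a critical space \cite{HTX2}. Ammari, Liard and Rouffort \cite{ALR} showed that uniqueness for weak solutions of the NLS implies uniqueness for the hierarchy, so that the underlying question is Kato's. The energy-critical and supercritical equations were treated by X.~Chen and Holmer \cite{CH1,CH2} and X.~Chen, Shen and Zhang \cite{CSZ}, and a condition like \eqref{tail} appears in \cite{CH1}. Recently X.~Chen, Holmer and Shen \cite{CHS} removed the smallness assumption of \cite{HTX2} in the defocusing case. Our deduction of Corollary \ref{cor:mass} from Theorem \ref{thm:main} uses their continuation argument, with mass in place of energy.

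For the cubic equation on tori, the range $s\ge\frac16$ for $d=1$ is due to Guo, Kwon and Oh \cite{GKO}. Herr and Sohinger \cite{HS} obtained $s>s_c$ for $d\ge4$, but needed $s>\frac7{12}$ for $d=2$ and $s>\frac45$ for $d=3$. On square tori, Kishimoto \cite{Kis} improved the last two thresholds to $\frac25$ and $\frac35$. These are the best results we know of before Theorem \ref{thm:tori}.

\subsection{Strategy of the proof}

The difference $w$ of two solutions satisfies $i\partial_tw+\Delta w=G$, with $G$ in $L^2_tL^p_x$ for some $p$ that may be as small as $1$. The dispersive estimate from $L^p$ to $L^{p'}$ has the singularity $|t|^{-\sigma}$, where $\sigma=d(\frac1p-\frac12)$. It is not integrable for $\sigma\ge1$, which is also the obstruction pointed out in \cite{HTX2}. For $\sigma>1$, a source in $L^2_tL^p_x$ can radiate an arbitrarily large mass in finite time.

We use the fact that our source does not do so, because $w$ is known to be bounded in $L^2$. With $W(t)=e^{-it\Delta}w(t)$, we have the identity
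\[
\int\|W(t+h)-W(t)\|_2^2\,dt=h\|W(T)-W(0)\|_2^2-2\operatorname{Re}\int_0^T\min(\rho,h)\,\B(\rho)\,d\rho,
\]
where $|\B(\rho)|\lesssim\rho^{-\sigma}\|G\|^2_{L^2L^p}$. The radiated mass appears only in the first term on the right. In the second term the weight vanishes at $\rho=0$, so all $\sigma<2$ are allowed. This gives $W$ some regularity in time. Strichartz estimates convert it into a bound for $w$ in $L^2_tL^r_x$ with $\frac1p-\frac1r<\frac2d$, which is the gain one has for the Laplacian. Iteration then settles the subcritical case.

At critical regularity we need equality of the exponents, which we obtain by the bilinear interpolation of Keel and Tao \cite{KT}. Since iteration no longer gains anything, we prove the estimate for sums of two spaces and absorb the potential there. A related phenomenon for the Helmholtz equation, where the vanishing of $\hat f$ on the sphere improves the solution, is due to Goldberg and Schlag \cite{GS} and Goldberg \cite{Gol}.

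On tori we first prove $u\in L^4_{t,x}$, using time intervals of length $1/N$ at frequency $N$ as in \cite{BGT,KoTz}. We then use the a priori $H^s$ bound to improve the Strichartz norms of $u$ step by step.

\subsection{Notation}

We write $L=i\partial_t+\Delta$ and $\D G(t)=-i\int_0^te^{i(t-t')\Delta}G(t')\,dt'$, so that $L\D G=G$. The space $L^kL^r$ is $L^k_t(I;L^r_x)$ unless another time interval is indicated. For $p\le2\le r$ we set
\[
\sigma(p)=d\Big(\frac1p-\frac12\Big),\qquad\beta(r)=\frac d2\Big(\frac12-\frac1r\Big).
\]
The dispersive estimate is $\|e^{it\Delta}\|_{L^p\to L^{p'}}\lesssim|t|^{-\sigma(p)}$. For $2\le r<\infty$ with $\beta(r)\le\frac12$, the pair $(1/\beta(r),r)$ is admissible, and we use the Strichartz estimates \cite{KT} for these pairs freely. For $d\ge3$ we put $2^*=\frac{2d}{d-2}$.

The letters $K,M,N$ denote dyadic numbers $\ge1$, except for $M$ in \eqref{gpbound}. The $P_N$ are smooth inhomogeneous Littlewood--Paley projections, and $u_N=P_Nu$. Uniqueness is local in time, so in its proofs we assume $T\le1$.

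\subsection{Organization of the paper}

Section \ref{sec:outline} reduces Theorem \ref{thm:main} to two propositions and proves the corollaries. The example of Theorem \ref{thm:4d} is constructed in Section \ref{sec:example}. Section \ref{sec:gain} contains the identity above and the resulting gain of integrability. The two propositions are proved in Sections \ref{sec:linear} and \ref{sec:cubic}, and Theorem \ref{thm:tori} in Section \ref{sec:tori}. Appendix \ref{app} supplies two estimates for the free evolution.

\section{Outline of the proof}\label{sec:outline}

\subsection{Setup}

The heart of the matter is a linear statement.

\begin{prop}\label{prop:linear}
Let $2\le q<\infty$ and $1<a<\infty$ satisfy $\frac1a+\frac1q\le1$. Let $0\le V\in L^\infty L^a$, and let $V_0\ge0$ be a constant. Suppose that $w\in L^\infty L^2\cap L^2L^q$ satisfies
\[
|Lw|\le(V+V_0)|w|,\qquad w(0)=0.
\]
Then $w=0$ in each of the following cases:
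\begin{enumerate}
\item[(i)] $a>d/2$;
\item[(ii)] $d\ge3$, $a=d/2$, $q>\frac d{d-2}$, and $\|V\|_{L^\infty L^{d/2}}\le\eps$ for a sufficiently small $\eps=\eps(d,q)>0$.
\end{enumerate}
\end{prop}

One point of the range \eqref{range} needs a preliminary gain, which uses the Sobolev regularity and not just the integrability of the solution.

\begin{prop}\label{prop:cubic}
Let $(d,\alpha,s)=(3,2,\frac12)$. If $\eps_0$ is small enough, every solution $u\in L^\infty H^{1/2}$ satisfying \eqref{tail} belongs to $L^2L^{31/10}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u,v$ be the two solutions and $w=u-v$. Put $q=\frac{2d}{d-2s}$ if $s<d/2$, and otherwise take any finite $q>\max\{2,\alpha+1,d\alpha/2\}$. Then $u,v\in L^\infty(L^2\cap L^q)$, and \eqref{range} gives $q\ge\alpha+1$ and $q\ge d\alpha/2$. Thus $a=q/\alpha$ satisfies $\frac1a+\frac1q\le1$ and $a\ge d/2$.

If $s>s_c$, then $a>d/2$. We apply Proposition \ref{prop:linear}(i) with $V=C_F(|u|^\alpha+|v|^\alpha)$.

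If $s=s_c$, then $a=d/2>1$, so $d\ge3$. The low-frequency parts of $u$ and $v$ are bounded functions. Hence \eqref{tail} and the Sobolev inequality give $|Lw|\le(V+V_0)|w|$ with $\|V\|_{L^\infty L^{d/2}}\le C\eps_0^\alpha$. Part (ii) applies unless $q=\frac d{d-2}$. Since $q\ge2$, this equality holds only for $(d,\alpha,s)=(4,1,0)$ and $(3,2,\frac12)$. The first case is excluded. In the second, Proposition \ref{prop:cubic} lets us apply (ii) with $q=\frac{31}{10}$.
\end{proof}

\subsection{Weak solutions of the mass-critical equation}

Dodson \cite{D1,D2} proved that each $u_0\in L^2$, with $\|u_0\|_2<\|R\|_2$ if $\lambda=-1$, has a global solution in $C(\R;L^2)\cap L^{2+4/d}(\R\times\R^d)$. This solution conserves mass.

\begin{proof}[Proof of Corollary \ref{cor:mass}]
Let $A=\sup_I\|u(t)\|_2^2$, and choose $t_0$ with $\|u(t_0)\|_2^2>A-\eps_0^2/4$. Let $v$ be Dodson's solution with $v(t_0)=u(t_0)$. The set of times at which $u=v$ is closed, by weak continuity. If $t_1$ belongs to it, then $\|u(t_1)\|_2=\|u(t_0)\|_2$, and weak continuity gives
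\[
\limsup_{t\to t_1}\|u(t)-u(t_1)\|_2^2\le A-\|u(t_1)\|_2^2<\eps_0^2/4.
\]
So \eqref{tail} holds on a neighborhood of $t_1$. Theorem \ref{thm:main}, applied in both time directions, shows that $u=v$ there. The set is therefore all of $I$.
\end{proof}

\subsection{Quantum de Finetti theorem and superposition}\label{sec:gp}

We follow the principle of \cite{ALR}, and use two known results.

The quantum de Finetti theorems (see \cite{LNR,CHPS}) state that an admissible or limiting sequence has the form $\gamma^{(k)}=\int(|\phi\ra\la\phi|)^{\otimes k}d\mu(\phi)$. Here $\mu$ is a unique Borel probability measure on the unit ball of $L^2$ that is invariant under $\phi\mapsto e^{i\theta}\phi$.

The superposition principle \cite[Theorem 7.1]{AT} concerns a Borel vector field $(c_j)$ on $\R^{\mathbb N}$ and a weakly continuous curve of probability measures $\mu_t$, with $\iint|c_j|\,d\mu_t\,dt<\infty$ for each $j$. If the continuity equation holds for all smooth cylindrical test functions, then the $\mu_t$ are the time marginals of a probability measure on the integral curves of $(c_j)$.

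\begin{proof}[Proof of Corollary \ref{cor:gp}]
Let $\mu_t$ be the de Finetti measure of a solution. Letting $k\to\infty$ in \eqref{gpbound} shows that $\mu_t$ is carried by the weakly compact set
\[
\mathcal X=\{\phi:\|\phi\|_2\le1,\ \||\nabla|^s\phi\|_2\le M\}.
\]
Choose $e_j\in C_c^\infty$ dense in $H^{d+2}$, and embed $\mathcal X$ in $\R^{\mathbb N}$ by the real and imaginary parts of $\la e_j,\phi\ra$. In these coordinates, each component of the vector field $c(\phi)=i\Delta\phi-iF(\phi)$ is a bounded Borel function on $\mathcal X$. The hierarchy says that
\[
\int\Phi\,d\mu_t-\int\Phi\,d\mu_0=\int_0^t\!\!\int d\Phi(\phi)[c(\phi)]\,d\mu_{t'}\,dt'
\]
for the monomials $\Phi(\phi)=\prod_{l=1}^k\la e_{i_l},\phi\ra\overline{\la e_{j_l},\phi\ra}$. For monomials with unequal numbers of conjugated and unconjugated factors, both sides vanish by invariance. Polynomials are dense in $C^1$ on bounded sets, so the continuity equation holds.

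Hence $\mu_t$ is the time marginal of a measure on integral curves. Almost every curve lies in $\mathcal X$ at all rational times, and so at all times. It is then a solution of the NLS in $L^\infty H^s$, and in case (2) it satisfies \eqref{tail}. By Theorems \ref{thm:main} and \ref{thm:tori}, evaluation at $t=0$ is injective on the Borel set of such curves. It is therefore a Borel isomorphism onto its image. Thus $\mu_0$ determines the measure on curves, and with it every $\mu_t$.
\end{proof}

\section{The exceptional example}\label{sec:example}

In this section $d=4$, and we prove Theorem \ref{thm:4d}. We first construct a singular profile. Let $A(y)$ solve
\[
A''+2A'+A^2=0,\qquad A(0)=\tfrac14,\qquad A'(0)=-\tfrac34A(0)^2.
\]
The function $\varrho=(1/A)'$ satisfies $\varrho'=1-2\varrho+2A\varrho^2$. While $0<A\le\frac14$, the right side is positive at $\varrho=\frac12$ and negative at $\varrho=1$. So $\frac12\le\varrho\le1$ for all $y\ge0$, and
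\[
(4+y)^{-1}\le A(y)\le(4+y/2)^{-1},\qquad|A'|\le A^2.
\]
Put $U(x)=|x|^{-2}A(-\log|x|)$ for $|x|<1$. Then $\Delta U=|x|^{-4}(A''+2A')=-U^2$ away from the origin. Moreover $U\in L^2$, because $\int_0^\infty A^2<\infty$, and $U\notin L^3$ near the origin. The boundary terms in Green's formula on $\{|x|>r\}$ are $O(A+|A'|)$ at $y=-\log r$, and they tend to zero with $r$. Hence $\Delta U+U^2=0$ in distributions on the whole ball.

Let $Q$ be the product of $U$ with a nonnegative smooth cutoff that equals $1$ near the origin. By shrinking the support we make $\|Q\|_2$ as small as we wish. The function $g=\Delta Q+Q^2$ is in $C_c^\infty$. Now $u=Q+v$ solves the equation with datum $u_0$ if
\begin{equation}\label{fixed}
v=e^{it\Delta}(u_0-Q)-\D g-\D\mathcal N(v),\qquad\mathcal N(v)=|Q+v|(Q+v)-Q^2.
\end{equation}
We have $\mathcal N(0)=0$ and $|\mathcal N(v)-\mathcal N(v')|\le2(Q+|v|+|v'|)|v-v'|$. Let $S=L^2L^4\cap L^3L^3$. We estimate the part bounded by $Q|v-v'|$ in $L^2L^{4/3}$, and the rest in $L^{3/2}L^{3/2}$. The Strichartz estimates give
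\[
\|\D(\mathcal N(v)-\mathcal N(v'))\|_{S\cap C_tL^2}\le C(\|Q\|_2+\|v\|_S+\|v'\|_S)\|v-v'\|_S.
\]
The $S$ norms of $e^{it\Delta}u_0$, $e^{it\Delta}Q$ and $\D g$ tend to zero with $T$. For small $\|Q\|_2$ and $T$, the contraction principle therefore gives a solution $v\in S\cap C(I;L^2)$ of \eqref{fixed}.

The same $T$ works for every translate $Q(\cdot-x_0)$. The resulting solutions $u^{x_0}$ satisfy $u^{x_0}-Q(\cdot-x_0)\in L^3L^3$. They are pairwise distinct, because the difference of two distinct translates of $Q$ is not in $L^3$. \qed

\section{Gain of integrability}\label{sec:gain}

\subsection{An identity for the increments}

For $G_1,G_2\in L^2(\R;L^2)$ and $\rho>0$ define
\[
\B(G_1,G_2;\rho)=\int_\R\la e^{-i\rho\Delta}G_1(t+\rho),G_2(t)\ra\,dt.
\]
The dispersive estimate and the Cauchy--Schwarz inequality give
\begin{equation}\label{disp}
|\B(G,G;\rho)|\lesssim\rho^{-\sigma(p)}\|G\|_{L^2L^p}^2,\qquad1\le p\le2.
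\end{equation}
Given $w$ on $I$ and $G=Lw$, we extend $G$ by zero. We put $W(t)=e^{-it\Delta}w(t)$, and extend $W$ by $W(0)$ for $t<0$ and by $W(T)$ for $t>T$.

\begin{lemma}\label{lem:id}
If $w\in C(I;L^2)$ and $G=Lw\in L^2L^2$, then for every $h>0$
\[
\int_\R\|W(t+h)-W(t)\|_2^2\,dt=h\|W(T)-W(0)\|_2^2-2\operatorname{Re}\int_0^T\min(\rho,h)\,\B(G,G;\rho)\,d\rho.
\]
\end{lemma}

\begin{proof}
Since $W'=-ie^{-it\Delta}G$, we have $\B(G,G;\rho)=\int\la W'(t+\rho),W'(t)\ra\,dt$. Write the increments of $W$ as integrals of $W'$ and expand the squares. This gives
\begin{align*}
\int_\R\|W(t+h)-W(t)\|_2^2\,dt&=2\operatorname{Re}\int_0^T(h-\rho)_+\,\B(G,G;\rho)\,d\rho,\\
\|W(T)-W(0)\|_2^2&=2\operatorname{Re}\int_0^T\B(G,G;\rho)\,d\rho.
\end{align*}
It remains to note that $(h-\rho)_+=h-\min(\rho,h)$.
\end{proof}

\subsection{Regularity in time}

For $z\in L^2(\R\times\R^d)$, let $\tilde z(\tau)\in L^2_x$ be the Fourier transform in time of $e^{-it\Delta}z(t)$. Put $\|z\|_{X^b}=\|\la\tau\ra^b\tilde z\|_{L^2_\tau L^2_x}$. Fix $\chi\in C_c^\infty(\R)$ with $\chi=1$ on $[0,1]$, and associate with $w$ the function
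\[
z(t)=\chi(t)e^{it\Delta}W(t),
\]
which equals $w$ on $I$.

\begin{lemma}\label{lem:weight}
Let $0\le b_0\le b_1<\frac12$ with $b_1>0$. For $\Lambda\ge2$ put $m(\tau)=\min\{|\tau|^{b_1},\Lambda^{b_1-b_0}|\tau|^{b_0}\}$. For $w$ as in Lemma \ref{lem:id},
\begin{equation}\label{weight}
\int(1+m(\tau)^2)\|\tilde z(\tau)\|_2^2\,d\tau\le C\|w\|_{L^\infty L^2}^2+C\int_0^1\rho\,m(1/\rho)^2\,|\B(G,G;\rho)|\,d\rho,
\end{equation}
where $C$ depends only on $b_0$ and $b_1$.
\end{lemma}

\begin{proof}
By Plancherel's theorem and Lemma \ref{lem:id}, for $0<h\le1$,
\begin{equation}\label{cos}
\int(1-\cos h\tau)\|\tilde z(\tau)\|_2^2\,d\tau\lesssim h\|w\|^2_{L^\infty L^2}+\int_0^1\min(\rho,h)|\B(G,G;\rho)|\,d\rho.
\end{equation}
The function $\omega(h)=m(1/h)^2$ is nonincreasing. We integrate \eqref{cos} against the measure $d\nu=-\omega'(h)\,dh$ on $(0,1]$.

For the right side, note that $\omega(h)\le(\rho/h)^{2b_1}\omega(\rho)$ for $h\le\rho$. Since $2b_1<1$,
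\[
\int\min(\rho,h)\,d\nu(h)\le\int_0^\rho\omega(h)\,dh\lesssim\rho\,\omega(\rho).
\]
Taking $\rho=1$ also gives $\int h\,d\nu\lesssim1$.

For the left side, we claim that $\int(1-\cos h\tau)\,d\nu(h)\gtrsim m(\tau)^2$ when $|\tau|\ge2$. If $|\tau|\le\Lambda$, restrict the integral to $1\le h|\tau|\le2$. If $|\tau|>\Lambda$ and $b_0>0$, restrict it to $\frac12\le h|\tau|\le1$. If $|\tau|>\Lambda$ and $b_0=0$, restrict it to $1\le h\Lambda\le2$, where the average of $1-\cos h\tau$ is bounded below. In each case the claim follows from the explicit form of $\omega'$.

The region $|\tau|\le2$ and the term $1$ in \eqref{weight} are controlled by $\|z\|_{L^2}\lesssim\|w\|_{L^\infty L^2}$.
\end{proof}

\subsection{The gain}

For $d\ge3$, let $\Sigma$ be the interior of the convex hull of the points
\[
(0,0),\quad(1,0),\quad(0,1),\quad(d/2,d/2).
\]
It contains $(\sigma,\sigma)$ for all $0<\sigma<d/2$. We use two estimates proved in Appendix \ref{app}:
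\begin{gather}
\|z\|_{L^2(\R;L^r)}\lesssim\|z\|_{X^{\beta(r)}}\qquad\text{if }2\le r<\infty,\ \beta(r)<\tfrac12,\label{embed}\\
\int_0^\infty\rho^{\frac{\sigma(p_1)+\sigma(p_2)}2-1}|\B(G_1,G_2;\rho)|\,d\rho\lesssim\|G_1\|_{L^2L^{p_1}}\|G_2\|_{L^2L^{p_2}}\qquad\text{if }(\sigma(p_1),\sigma(p_2))\in\Sigma.\label{KT}
\end{gather}

\begin{prop}\label{prop:gain}
Let $w\in L^\infty L^2$.
\begin{enumerate}
\item[(a)] If $Lw\in L^2L^p$ with $1\le p\le2$, then $w\in L^2L^r$ for every $2\le r<\infty$ such that $\beta(r)<\min\{\frac12,1-\frac{\sigma(p)}2\}$.
\item[(b)] Let $d\ge3$ and $0\le b_0<b_1<\frac12$, and suppose that $(2-2b_i,2-2b_j)\in\Sigma$ for $i,j\in\{0,1\}$. Define $r_i,p_i$ by $\beta(r_i)=b_i$ and $\frac1{p_i}=\frac1{r_i}+\frac2d$, and put $\delta=b_1-b_0$. If $Lw=G_0+G_1$ and $\Lambda\ge2$, then $w=w_0+w_1$ with
\[
\Lambda^\delta\|w_0\|_{L^2L^{r_0}}+\|w_1\|_{L^2L^{r_1}}\le C\big(\|w\|_{L^\infty L^2}+\Lambda^\delta\|G_0\|_{L^2L^{p_0}}+\|G_1\|_{L^2L^{p_1}}\big),
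\]
where $C$ depends only on $d,b_0,b_1$.
\end{enumerate}
\end{prop}

\begin{proof}
Convolve in $x$ with a smooth approximate identity. This puts the sources in $L^2L^2$ and does not increase any of the norms involved. The left side of \eqref{weight} is lower semicontinuous under convergence in $L^2$. It therefore suffices to bound the right side of \eqref{weight} for the regularized functions.

For (a), we may assume $r>2$ and take $b_0=b_1=\beta(r)$. By \eqref{disp}, the last term in \eqref{weight} is at most
\[
C\|Lw\|^2_{L^2L^p}\int_0^1\rho^{1-2\beta(r)-\sigma(p)}\,d\rho<\infty.
\]
Thus $z\in X^{\beta(r)}$, and we conclude by \eqref{embed}.

For (b), note that $\sigma(p_i)=2-2b_i$, and that for $i,j\in\{0,1\}$
\[
\rho\,m(1/\rho)^2\le\Lambda^{(2-i-j)\delta}\rho^{1-b_i-b_j}.
\]
We expand $\B(G,G;\rho)$ into the four terms $\B(G_i,G_j;\rho)$ and apply \eqref{KT} to each. The last term in \eqref{weight} is then at most $C(\Lambda^\delta\|G_0\|_{L^2L^{p_0}}+\|G_1\|_{L^2L^{p_1}})^2$. Let $z_0$ and $z_1$ be the parts of $z$ with $|\tau|>\Lambda$ and $|\tau|\le\Lambda$. The left side of \eqref{weight} controls $\Lambda^{2\delta}\|z_0\|^2_{X^{b_0}}+\|z_1\|^2_{X^{b_1}}$. We apply \eqref{embed} and let $w_i$ be the restriction of $z_i$ to $I$.
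\end{proof}

\section{Proof of Proposition \ref{prop:linear}}\label{sec:linear}

Write $Lw=\tilde Vw+\tilde V_0w$ with measurable functions $|\tilde V|\le V$ and $|\tilde V_0|\le V_0$. Put
\[
w^\flat=\D(\tilde V_0w),\qquad w^\sharp=w-w^\flat=\D(\tilde Vw).
\]
By the Strichartz estimates, $w^\flat\in L^\infty L^2$, and $w^\flat\in L^2L^r$ for all $2\le r<\infty$ with $\beta(r)\le\frac12$. In particular $w^\sharp\in L^\infty L^2$. Let
\[
r_*=\frac{2a}{a-1},\qquad\text{so that}\qquad\frac1a+\frac1{r_*}=\frac1{r_*'},\qquad\beta(r_*)=\frac d{4a}\le\frac12.
\]
We claim that
\begin{equation}\label{claim}
w\in L^2L^{r_*}.
\end{equation}

Let us first see that this proves the proposition. Put $k=1/\beta(r_*)\ge2$. By \eqref{claim} we have $\tilde Vw\in L^{k'}L^{r_*'}$, so $w\in L^kL^{r_*}$. Let $Y(t)$ be the norm of $w$ in $L^\infty L^2\cap L^kL^{r_*}$ on $[0,t]$. The Strichartz estimates give
\[
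Y(t)\le C\big(t^{1-2/k}\|V\|_{L^\infty L^a}+tV_0\big)Y(t).
\]
In case (i) we have $k>2$, and in case (ii) $V$ is small. So $Y(t)=0$ for a $t>0$ depending only on the norms of the potentials. Repeating the argument gives $w=0$ on $I$.

If $q\ge r_*$, then \eqref{claim} follows by interpolation. Assume from now on that $q<r_*$.

\subsection{The subcritical case}

Let $a>d/2$, and suppose that $w\in L^2L^r$ for some $r\in[q,r_*)$. Then $Lw^\sharp\in L^2L^p$ with $\frac1p=\frac1a+\frac1r$. We have $1\le p<2$, and
\[
1-\frac{\sigma(p)}2=\beta(r)+\Big(1-\frac d{2a}\Big).
\]
Since $\beta(r_*)<\frac12$, Proposition \ref{prop:gain}(a) shows that $w^\sharp$, and hence $w$, belongs to $L^2L^{\tilde r}$ whenever $2\le\tilde r\le r_*$ and $\beta(\tilde r)<\beta(r)+1-\frac d{2a}$. The increment $1-\frac d{2a}$ is positive and independent of $r$. Starting from $r=q$, we reach \eqref{claim} in finitely many steps.

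\subsection{The critical case}

Now $a=d/2$ and $r_*=2^*$. Let $b_0=\beta(q)\in[0,\frac12)$. The hypothesis $q>\frac d{d-2}$ means that $2-2b_0<d/2$. So the segment $\{(\sigma,\sigma):1\le\sigma\le2-2b_0\}$ is a compact subset of $\Sigma$. We can therefore choose
\[
b_0<b_1<\dots<b_l<\tfrac12,
\]
depending only on $d$ and $q$, such that each consecutive pair satisfies the hypothesis of Proposition \ref{prop:gain}(b), and such that $(2-2b_l,2b_l)\in\Sigma$. Define $r_j,p_j$ from $b_j$ as in that proposition.

We show by induction that $w^\sharp\in L^2L^{r_j}$. This holds for $r_0=q$. All steps are alike, so we write the step from $r_0$ to $r_1$. Put
\[
\mathcal K(\Lambda)=\inf\big\{\Lambda^\delta\|w_0\|_{L^2L^{r_0}}+\|w_1\|_{L^2L^{r_1}}:\ w^\sharp=w_0+w_1\big\}.
\]
This is finite by the induction hypothesis. Each decomposition of $w^\sharp$ gives a decomposition
\[
Lw^\sharp=\tilde Vw_0+\tilde V(w_1+w^\flat),
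\]
and multiplication by $\tilde V$ maps $L^2L^{r_i}$ to $L^2L^{p_i}$ with norm at most $\eps$. Hence Proposition \ref{prop:gain}(b) yields
\[
\mathcal K(\Lambda)\le C\|w^\sharp\|_{L^\infty L^2}+C\eps\,\mathcal K(\Lambda)+C\eps\|w^\flat\|_{L^2L^{r_1}}.
\]
If $C\eps\le\frac12$, then $\mathcal K(\Lambda)$ is bounded independently of $\Lambda$. As $\Lambda\to\infty$, nearly optimal decompositions have $w_0\to0$ in $L^2L^{r_0}$ and $w_1$ bounded in $L^2L^{r_1}$. Fatou's lemma gives $w^\sharp\in L^2L^{r_1}$, which completes the induction.

We now have $w\in L^2L^{r_l}$. Since $\sigma(p_l)=2-2b_l$ and $\sigma(r_l')=2b_l$, the weight in \eqref{KT} for this pair of exponents is $1$. By duality, \eqref{KT} then gives
\[
\|\D G\|_{L^2L^{r_l}}\lesssim\|G\|_{L^2L^{p_l}},
\]
which is one of the estimates of \cite{Fos,Vil}. For small $\eps$, the linear map $\mathcal Tf=\D(\tilde Vf)$ is thus a contraction on $L^2L^{r_l}$. By the endpoint Strichartz estimate it is also a contraction on $L^2L^{2^*}$. The equation $w=w^\flat+\mathcal Tw$ gives $w=\sum_{j\ge0}\mathcal T^jw^\flat$ in the first space. Since $w^\flat\in L^2L^{2^*}$, the series also converges in the second. This proves \eqref{claim}. \qed

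\section{Proof of Proposition \ref{prop:cubic}}\label{sec:cubic}

Here $d=3$. Define functions of time by
\[
c_N=N^{1/2}\|u_N\|_2,\qquad f_N=N^{-1}\|u_N\|_\infty,\qquad e_K=\sup_N\,\min(1,N/K)^{1/8}f_N.
\]
By Bernstein's inequality $f_N\lesssim c_N$, so all these functions are bounded. By \eqref{tail}, there is $N_0$ such that $\sum_{M>N_0}c_M^2\lesssim\eps_0^2$ at all times. We shall prove that
\begin{equation}\label{env}
\|e_K\|_{L^2(I)}\le C_uK^{-1/8},
\end{equation}
where $C_u$ denotes constants that may depend on $u$. This suffices. Indeed $\|u_K\|_r\lesssim_uK^{1-3/r}e_K^{1-2/r}$, so $\|u_K\|_{L^2L^r}\lesssim_uK^{1-\frac3r-\frac18(1-\frac2r)}$. The exponent is negative for $r<\frac{22}7$, and in particular for $r=\frac{31}{10}$.

Fix $N$, and put $u'=\sum_{N_0<M\le N}u_M$ and $u''=\sum_{M>\max(N,N_0)}u_M$. By \eqref{F} we can write $F(u)=G^0+G'+G''$ with
\[
|G^0|\lesssim|u|+|P_{\le N_0}u|^3,\qquad|G'|\lesssim|u'|^3,\qquad|G''|\lesssim|u''|^3.
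\]
The source $G^0$ is bounded in $L^\infty L^2$ uniformly in $N$. By Bernstein's inequality and the Strichartz estimate in $L^2L^6$, the function
\[
a_N(t)=N^{-1}\big\|P_N\big(e^{it\Delta}u(0)+\D G^0(t)\big)\big\|_\infty
\]
satisfies $\|a_N\|_{L^2(I)}\le C_uN^{-1/2}$.

For $G''$ we use a refined Sobolev inequality of the type in \cite{GMO}. With all frequencies above $\max(N,N_0)$,
\[
\|G''\|_1\lesssim\sum_{M_1\le M_2\le M_3}\|u_{M_1}\|_\infty\|u_{M_2}\|_2\|u_{M_3}\|_2\lesssim e_N\sum_{M_2\le M_3}\Big(\frac{M_2}{M_3}\Big)^{1/2}c_{M_2}c_{M_3}\lesssim\eps_0^2\,e_N.
\]
For $G'$ we take $p=\frac{12}{11}$. Interpolation between $L^2$ and $L^\infty$ gives $\|u_M\|_{3p}^3\lesssim M^{1/4}c_M^2f_M$, and $f_M\le(N/M)^{1/8}e_N$ for $M\le N$. Summing over $M$, we get
\[
\|G'\|_{12/11}\lesssim\eps_0^2N^{1/4}e_N.
\]

The dispersive and Bernstein inequalities give
\begin{equation}\label{kernel}
\|P_Ne^{it\Delta}\|_{L^p\to L^\infty}\lesssim N^{d/p}\la N^2t\ra^{-\sigma(p)},\qquad1\le p\le2.
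\end{equation}
For $p=1$ and $p=\frac{12}{11}$ we have $\sigma(p)>1$. So
\[
N^{-1}\|P_N\D G(t)\|_\infty\lesssim N^{3/p-3}\mathcal M(\|G\|_p)(t),
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator in time, applied to functions extended by zero. Altogether,
\[
f_N\le a_N+C\eps_0^2\,\mathcal Me_N,
\]
with $C$ depending only on $C_F$. Multiply by $\min(1,N/K)^{1/8}$ and use $\min(1,N/K)^{1/8}e_N\le e_K$. Taking the supremum over $N$ gives
\[
e_K\le\sum_N\min(1,N/K)^{1/8}a_N+C\eps_0^2\,\mathcal Me_K.
\]
The sum has $L^2$ norm at most $C_uK^{-1/8}$. Since $\mathcal M$ is bounded on $L^2$, the last term can be absorbed for small $\eps_0$. This proves \eqref{env}. \qed

\section{Proof of Theorem \ref{thm:tori}}\label{sec:tori}

We may assume that $s=\frac13$ if $d=2$, and that $s=\frac12+\delta$ with $0<\delta<\frac12$ if $d=3$. Let $u\in L^\infty H^s$ be a solution. Implicit constants in bounds for $u$ may depend on $u$ and on the torus.

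\subsection{The solution lies in $L^4$}

By Poisson summation, \eqref{kernel} remains true on $\T^d$ for $|t|\le1/N$; compare \cite{BGT}. Let $J$ be an interval of length at most $1/N$, and let $\eps>0$. The $TT^*$ argument with \eqref{kernel} for $p=1$ gives
\[
\|P_Ne^{it\Delta}f\|_{L^2(J;L^\infty)}\lesssim N^{d/2-1+\eps}\|f\|_2.
\]
If $\sigma(p)\ge1$, Young's inequality bounds the Duhamel term on $J$ by $N^{d/p-2+\eps}\|F(u)\|_{L^2(J;L^p)}$. Summing the squares over $O(N)$ such intervals, we find
\begin{equation}\label{short}
\|u_N\|_{L^2L^\infty}\lesssim N^\eps\big(N^{\frac{d-1}2-s}+N^{\frac dp-2}\|F(u)\|_{L^2L^p}\big).
\end{equation}
We shall combine this with
\begin{equation}\label{L4}
\|u_N\|_{L^4L^4}^2\le\|u_N\|_{L^2L^\infty}\|u_N\|_{L^\infty L^2}\lesssim N^{-s}\|u_N\|_{L^2L^\infty}.
\end{equation}

If $d=2$, then $F(u)\in L^\infty L^1$. Taking $p=1$ in \eqref{short} bounds \eqref{L4} by $N^{-1/6+\eps}$.

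If $d=3$, suppose that $\|u_N\|_{L^2L^\infty}\lesssim N^\theta$ for some $\theta\in(\frac12,1]$. This is true for $\theta=1$ by Bernstein's inequality. Define $p\in(1,\frac65]$ by $\frac3p-2=\max\{\frac12,\theta-\delta\}$. Interpolation and Bernstein's inequality give $\|u_N\|_{3p}^3\lesssim N^{3-3/p-2s}\|u_N\|_\infty$, and hence
\[
\|u_N\|^3_{L^6L^{3p}}\lesssim N^{3-3/p-2s+\theta}\le N^{-\delta}.
\]
Thus $F(u)\in L^2L^p$. By \eqref{short}, we may replace $\theta$ by $\max\{\frac12,\theta-\delta\}+\frac\delta2$. After finitely many steps $\theta=\frac12+\frac\delta2$, and \eqref{L4} is bounded by $N^{-\delta/2}$.

In both cases we can sum over $N$, and we obtain $u\in L^4L^4$.

\subsection{A Strichartz norm}

Fix $\eta$ with $\frac{d-2}4<\eta<\frac s2$. Let $\mathcal C_K$ be the standard partition of frequency space into cubes of side $K$, and let $P_C$ be the Fourier projection onto a cube $C$. The estimate of Bourgain and Demeter \cite{BD}, together with Galilean invariance, states that for every $\eps>0$
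\[
\|e^{it\Delta}P_Cf\|_{L^4([0,1]\times\T^d)}\lesssim K^{\frac{d-2}4+\eps}\|P_Cf\|_2,\qquad C\in\mathcal C_K.
\]
Following the cube decomposition of Bourgain \cite{Bou}, define for trigonometric polynomials
\[
\|f\|_E=\sup_KK^{-\eta}\Big(\sum_{C\in\mathcal C_K}\|P_Cf\|_4^2\Big)^{1/2},\qquad\|G\|_{E^*}=\sup_{\|f\|_E\le1}|\la G,f\ra|.
\]
The $P_N$ are uniformly bounded on $E$. Bounding the supremum by a sum and using Minkowski's inequality, we get $\|e^{it\Delta}f\|_{L^4E}\lesssim\|f\|_2$. Duality and the Christ--Kiselev lemma \cite{CK} then give, for $J=[t_0,t_1]\subset I$ and $f$ with bounded frequency support,
\begin{equation}\label{strE}
\|f\|_{L^4(J;E)}\lesssim\|f(t_0)\|_2+\|Lf\|_{L^{4/3}(J;E^*)}.
\end{equation}
Split $I$ into $l$ intervals on which $Lf$ has equal norms, and apply \eqref{strE} on each. This bounds $\|f\|_{L^4E}$ by $Cl^{1/4}(\|f\|_{L^\infty L^2}+l^{-3/4}\|Lf\|_{L^{4/3}E^*})$. Optimizing in $l$ yields
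\begin{equation}\label{subdiv}
\|f\|_{L^4E}\lesssim\|f\|_{L^\infty L^2}+\|f\|_{L^\infty L^2}^{2/3}\|Lf\|_{L^{4/3}E^*}^{1/3}.
\end{equation}

If $g$ has frequencies of size $O(K)$, then $\|g\|_4\lesssim K^\eta\|g\|_E$. Moreover the products $gP_Cf$, $C\in\mathcal C_K$, are almost orthogonal in $L^2$. Hence
\begin{equation}\label{bil}
\|fg\|_2\lesssim K^{2\eta}\|f\|_E\|g\|_E.
\end{equation}
Put $\|v\|_{Z^\kappa}=\sup_NN^\kappa\|v_N\|_{L^4E}$.

\begin{lemma}\label{lem:tri}
Let $\kappa>\frac23\eta$ and $\kappa\ne2\eta$. For $v_1,v_2,v_3\in L^4L^4\cap Z^\kappa$,
\[
\|P_N(v_1\overline{v_2}v_3)\|_{L^{4/3}E^*}\lesssim N^{-\kappa+2(2\eta-\kappa)_+}\prod_{j=1}^3\|v_j\|_{Z^\kappa}.
\]
The same holds on every subinterval of $I$.
\end{lemma}

\begin{proof}
Normalize $\|v_j\|_{Z^\kappa}=1$. Decompose the three factors dyadically, call the pieces $f_1,f_2,f_3$ in decreasing order of their frequencies $M_1\ge M_2\ge M_3$, and pair with $P_N\varphi$, where $\|\varphi\|_E\le1$. The pairing vanishes unless $M_1\sim N$, or $M_1\sim M_2\gg N$.

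In the first case we bound it by $\|f_1f_2\|_2\|f_3P_N\varphi\|_2$. By \eqref{bil} and H\"older's inequality in time, the total contribution is at most
\[
CN^{-\kappa}\Big(\sum_{M\lesssim N}M^{2\eta-\kappa}\Big)^2\lesssim N^{-\kappa+2(2\eta-\kappa)_+}.
\]
In the second case we use $\|f_1f_3\|_2\|f_2P_N\varphi\|_2$, and the contribution is at most
\[
CN^{2\eta}\sum_{M_1\ge N}M_1^{-2\kappa}\sum_{M_3\le M_1}M_3^{2\eta-\kappa}\lesssim N^{2\eta-2\kappa+(2\eta-\kappa)_+}.
\]
The sum converges because $3\kappa>2\eta$, and the result is no larger than the first bound.
\end{proof}

\subsection{Conclusion}

Since $F(u)\in L^{4/3}L^{4/3}$, we have $\|P_NF(u)\|_{L^{4/3}E^*}\lesssim N^\eta$. Applying \eqref{subdiv} to $u_N$ shows that $u\in Z^\kappa$ with $\kappa=\frac13(2s-\eta)>\eta$.

Whenever $u\in Z^\kappa$ with $\eta\le\kappa<2\eta$, Lemma \ref{lem:tri} and \eqref{subdiv} give
\[
\|u_N\|_{L^4E}\lesssim N^{-s}+N^{-\frac23s+\frac13(4\eta-3\kappa)}.
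\]
So $\kappa$ can be replaced by $\min\{s,\kappa+\frac23(s-2\eta)\}$. As $s>2\eta$, finitely many steps give $u\in Z^\kappa$ for some $\kappa>2\eta$. If a step lands exactly on $2\eta$, we first decrease $\kappa$ slightly.

Let $u,v$ be two solutions, and take $2\eta<\kappa'<\kappa$ with $u,v\in Z^\kappa$. Their $Z^{\kappa'}$ norms on an interval $J$ tend to zero uniformly as $|J|\to0$. If $u=v$ at the left endpoint of $J$, then \eqref{strE} and Lemma \ref{lem:tri} give
\[
\|u-v\|_{Z^{\kappa'}(J)}\lesssim\big(\|u\|^2_{Z^{\kappa'}(J)}+\|v\|^2_{Z^{\kappa'}(J)}\big)\|u-v\|_{Z^{\kappa'}(J)}.
\]
Hence $u=v$ on $J$ if $J$ is short, and by iteration on $I$. \qed

\appendix

\section{Estimates for the free evolution}\label{app}

Both proofs use real interpolation in the form
\begin{equation}\label{LP}
(L^2L^{r_0},L^2L^{r_1})_{\theta,2}=L^2L^{r,2},\qquad\frac1r=\frac{1-\theta}{r_0}+\frac\theta{r_1},\quad r_0\ne r_1,
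\end{equation}
where $L^{r,2}$ is the Lorentz space; see \cite{BL} and \cite[Section 6]{KT}.

\begin{proof}[Proof of \eqref{embed}]
The case $r=2$ is Plancherel's theorem. Let $r>2$ and $\beta=\beta(r)$. Suppose first that $\tilde z$ is supported in $|\tau|\le\Lambda$, with $\Lambda\ge1$. On an interval $J$ of length $1/\Lambda$, H\"older's inequality and the Strichartz estimate give
\begin{align*}
\|z\|_{L^2(J;L^r)}&\lesssim\Lambda^{\beta-1/2}\Big(\inf_{t\in J}\|z(t)\|_2+\|Lz\|_{L^1(J;L^2)}\Big)\\
&\le\Lambda^\beta\big(\|z\|_{L^2(J;L^2)}+\Lambda^{-1}\|Lz\|_{L^2(J;L^2)}\big).
\end{align*}
Summing the squares over $J$ and using $\|Lz\|_{L^2}\le\Lambda\|z\|_{L^2}$, we obtain $\|z\|_{L^2L^r}\lesssim\Lambda^\beta\|z\|_{L^2}$.

For general $z$, let $z^{(\Lambda)}$ be its dyadic pieces in $\tau$. Then
\[
\|z\|_{L^2L^r}\lesssim\sum_\Lambda\Lambda^{\beta(r)}\|z^{(\Lambda)}\|_{L^2}.
\]
Apply this with two exponents on either side of $r$, and interpolate by \eqref{LP}. This replaces the $\ell^1$ sum by an $\ell^2$ sum and gives $X^{\beta(r)}\subset L^2L^{r,2}\subset L^2L^r$.
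\end{proof}

\begin{proof}[Proof of \eqref{KT}]
This is the argument of Keel and Tao \cite{KT}, with a power weight. Write $\sigma_i=\sigma(p_i)$. Fix a measurable function $\varphi$ with $|\varphi|\le1$, and for $j\in\mathbb Z$ put
\[
T_j(G_1,G_2)=\int_{2^j}^{2^{j+1}}\varphi(\rho)\,\B(G_1,G_2;\rho)\,d\rho.
\]
We claim that, uniformly in $\varphi$ and for $(\sigma_1,\sigma_2)$ in the closure of $\Sigma$,
\begin{equation}\label{Tj}
|T_j(G_1,G_2)|\lesssim2^{j(1-\frac{\sigma_1+\sigma_2}2)}\|G_1\|_{L^2L^{p_1}}\|G_2\|_{L^2L^{p_2}}.
\end{equation}
At $(0,0)$ this follows from unitarity, and at $(d/2,d/2)$ from the dispersive estimate. At $(1,0)$, the dual endpoint Strichartz estimate gives, for each $t$,
\[
\Big\|\int_{2^j}^{2^{j+1}}\varphi(\rho)e^{-i\rho\Delta}G_1(t+\rho)\,d\rho\Big\|_2\lesssim\|G_1\|_{L^2([t+2^j,\,t+2^{j+1}];L^{p_1})}.
\]
The right side has norm $2^{j/2}\|G_1\|_{L^2L^{p_1}}$ in $L^2_t$, which proves \eqref{Tj} at this point. The point $(0,1)$ is symmetric, and complex interpolation gives the claim.

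We now use bilinear real interpolation \cite[3.13.5(b)]{BL}. It states that a bilinear map which is bounded from $A_0\times B_0$ to $C_0$, and from both $A_0\times B_1$ and $A_1\times B_0$ to $C_1$, is bounded from
\[
(A_0,A_1)_{1/3,2}\times(B_0,B_1)_{1/3,2}\quad\text{to}\quad(C_0,C_1)_{2/3,1}.
\]
Given $(\sigma_1,\sigma_2)\in\Sigma$ and a small $\epsilon>0$, let $A_0,A_1$ be the spaces $L^2L^p$ with $\sigma(p)=\sigma_1-\epsilon$ and $\sigma(p)=\sigma_1+2\epsilon$. Define $B_0,B_1$ in the same way from $\sigma_2$. By \eqref{Tj}, the map $(G_1,G_2)\mapsto(T_j)_j$ satisfies the hypotheses, with $C_0$ and $C_1$ weighted $\ell^\infty$ spaces. The space $(C_0,C_1)_{2/3,1}$ is $\ell^1$ with the weight $2^{j(\frac{\sigma_1+\sigma_2}2-1)}$. By \eqref{LP} and the inclusion $L^p\subset L^{p,2}$ for $p\le2$,
\[
\sum_j2^{j(\frac{\sigma_1+\sigma_2}2-1)}|T_j(G_1,G_2)|\lesssim\|G_1\|_{L^2L^{p_1}}\|G_2\|_{L^2L^{p_2}}.
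\]
Choosing $\varphi$ so that $\varphi\B=|\B|$ gives \eqref{KT}.
\end{proof}

\end{document}
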